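\documentclass[reqno,a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.25cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\YM}{\mathrm{YM}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\mt}{\mathcal{T}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{A non-compactness result on the Yang--Mills equation:\\ failure of the energy gap in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
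\maketitle

\begin{abstract}
Let $P$ be an $SU(2)$-bundle over a closed oriented Riemannian four-manifold. The energy gap problem asks whether a Yang--Mills connection on $P$ whose energy is close enough to the topological lower bound must be an instanton. We show that the answer is negative. On $2\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, among other manifolds, we construct a smooth metric for which the bundle with $c_2=1$ carries a bubbling sequence of Yang--Mills connections with energies larger than $8\pi^2$ and converging to $8\pi^2$. Each of them is a local minimizer. In particular, the set of Yang--Mills energies on a fixed bundle need not be discrete.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
Let $(X,g)$ be a closed oriented Riemannian four-manifold and $P\to X$ a principal $SU(2)$-bundle with $c_2(P)\ge0$. By the Chern--Weil formula, the energy of a connection $A$ on $P$ satisfies
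\begin{equation}\label{eq-CW}
\YM_g(A):=\int_X|F_A|^2dv_g=8\pi^2c_2(P)+2\int_X|F_A^+|^2dv_g .
\end{equation}
Its critical points are the Yang--Mills connections, that is, the solutions of $d_A^*F_A=0$. The instantons, defined by $F_A^+=0$, are those which attain the topological bound. Two basic questions concern the critical values.
\begin{itemize}
\item[(Q1)] \emph{Energy gap.} Is there $\varepsilon=\varepsilon(X,g,P)>0$ such that every Yang--Mills connection with $\|F_A^+\|_{L^2}<\varepsilon$ is an instanton?
\item[(Q2)] \emph{Discreteness.} Is the set of critical values of $\YM_g$ free of finite accumulation points?
\end{itemize}
The energy is real analytic, so by the \L ojasiewicz--Simon inequality it takes finitely many values on a compact family of solutions. Both are therefore questions about bubbling.

\medskip
The first gap theorems are due to Bourguignon and Lawson \cite{BL}. Min-Oo \cite{MO} and Parker \cite{Pa} answered (Q1) affirmatively when the Weitzenb\"ock curvature on $\Lambda^+$ is positive, and Gursky, Kelleher and Streets \cite{GKS} found a conformally invariant version. Feehan \cite{Fe1} proved the gap for \emph{good} metrics, for which the instantons in the Uhlenbeck compactification are unobstructed. This covers generic metrics under topological restrictions. For arbitrary metrics he proved a gap above the flat connections \cite{Fe2}. Non-minimal solutions exist \cite{SSU,Pa2}, and an obstruction to their bubbling was found by Yin \cite{Yi}. An affirmative answer to (Q2) for every smooth metric was put forward in the preprint \cite{Fe3}. We know of no published proof, and of no earlier counterexample to (Q1) or (Q2).

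\medskip
For the Yamabe equation, the corresponding compactness fails in high dimensions by the work of Brendle \cite{Br} and Brendle--Marques \cite{BM}. Kim, Musso and Wei \cite{KMW} carried their construction over to the fractional Yamabe problem, and our starting point is the scheme of that paper. One reduces the energy to a function of the center and the scale of a bubble, and chooses a small perturbation of the metric for which the main part of this function has a strict local minimum. One then superposes infinitely many such perturbations in shrinking balls. Recent applications to other Yamabe-type equations include \cite{DLW,GKW,WX}.

We apply this scheme to the Yang--Mills equation, and answer (Q1) and (Q2) in the negative.

\begin{thm}\label{thm-main}
Let $Y$ be a closed connected oriented smooth four-manifold with $b_1(Y)=0$ and $b^+(Y)=2$. Let $X=Y\#\overline{\mathbb{CP}}{}^2$, and let $P\to X$ be the $SU(2)$-bundle with $c_2(P)=1$. There are a $C^\infty$ metric $g$ on $X$, a point $q\in X$ and smooth Yang--Mills connections $\{A_m\}_{m\in\mathbb N}$ on $P$ with the following properties.
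\begin{enumerate}
\item $\YM_g(A_m)>8\pi^2$ for every $m$, and $\YM_g(A_m)\to8\pi^2$ as $m\to\infty$.
\item Each $A_m$ minimizes $\YM_g$ among all smooth connections in an $L^4$-neighborhood of $A_m$.
\item $|F_{A_m}|^2dv_g\rightharpoonup8\pi^2\delta_q$ as $m\to\infty$.
\end{enumerate}
\end{thm}

A compact connected non-abelian Lie group $G$ receives a nontrivial homomorphism from $SU(2)$. Extending the structure group, or pulling back to $X\times T^{n-4}$, preserves the Yang--Mills equation and multiplies the energy by a positive constant. This gives the following.

\begin{cor}
For every such $G$ and every $n\ge4$, there is a $G$-bundle over a closed Riemannian $n$-manifold whose set of Yang--Mills energies has a finite accumulation point.
\end{cor}

The theorem does not decide (Q2) for the round sphere or for real analytic metrics.

\medskip
We describe the mechanism. Since $b^+(X)=2$, the harmonic self-dual forms are spanned by the real and imaginary parts of one complex form $\Omega$. Near a zero of $\Omega$, the obstruction to solving $F_A^+=0$ with a bubble of center $p$ and scale $\lambda$ is, at main order,
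\[\lambda^2\Omega(p)+\lambda^4\Psi\in\C\otimes\Lambda^+\cong\R^6 .\]
The first term was found by Taubes \cite{Ta} and Donaldson \cite{Do}. The vector $\Psi$ is a nonlocal quantity which we identify below. There are five parameters and six equations, and we arrange that the norm of the obstruction has a positive local minimum.

Two features differ from \cite{Br,KMW}. There the nonlocal terms are negligible because the dimension is large, whereas here $\Psi$ is a main term and must be shown not to vanish in a suitable direction. Moreover, no perturbation may destroy the zeros of $\Omega$ needed at later stages. We therefore start from a form vanishing along a surface, and use only perturbations that leave $\Omega$ unchanged outside their support.

\medskip\noindent\textbf{Structure of this paper.}
Section \ref{sec-set} introduces the bubbles, the vector $\Psi$ and the background metrics. Section \ref{sec-red} contains the reduction, and Section \ref{sec-exp} the expansion of the obstruction. Theorem \ref{thm-main} is proved in Section \ref{sec-conc}. The background metrics are constructed in Appendix \ref{sec-app}.

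\medskip\noindent\textbf{Notation.}

\smallskip\noindent - $\|\cdot\|_s$ is the $L^s$-norm, and $|\xi|^2=-\operatorname{tr}\xi^2$ on $\su$. The $L^4$-norm of $1$-forms and the $L^2$-norm of $2$-forms are conformally invariant.

\smallskip\noindent - $(i,j,k)$ is always a cyclic permutation of $(1,2,3)$. We fix a basis of $\su$ with $[e_i,e_j]=-2e_k$. In a trivialization, $A=\sum A^ke_k$ has curvature $F_A^k=dA^k-2A^i\wedge A^j$.

\smallskip\noindent - On $\R^4=\C^2$ we put $z=x_0+ix_1$, $w=x_2+ix_3$ and
\[\eta_1=\tfrac i2(dz\wedge d\bar z+dw\wedge d\bar w),\qquad\eta_2+i\eta_3=\Theta:=dz\wedge dw .\]
The real forms $\eta_k$ are a basis of $\Lambda^+$. A self-dual form is written $\Omega=\sum\Omega^k\eta_k$.

\smallskip\noindent - $\mh_g$ is the space of real closed $g$-self-dual $2$-forms, and $d^+$ is the self-dual part of $d$.

\section{Setting of the problem}\label{sec-set}
From now on $X$ and $P$ are as in Theorem \ref{thm-main}. Thus $b_1(X)=0$ and $b^+(X)=2$.

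\subsection{Connections of finite energy}
Fix a smooth connection $A_0$, and let $\ma$ be the set of connections $A_0+b$ with $b\in L^4$ and $d_{A_0}b\in L^2$. Gauge transformations of class $W^{1,4}$ act on $\ma$ and preserve the energy.

If $b\in L^4$ and $d_{A_0}^+b\in L^2$, the Hodge decomposition gives locally $b=d\phi+b'$ with $\phi\in W^{1,4}$ and $b'\in W^{1,2}$. Hence $A_0+b\in\ma$. By mollification, smooth forms are dense for the norm $\|b\|_4+\|d_{A_0}b\|_2$, so \eqref{eq-CW} holds on $\ma$. The terms of second order in $b$ in that identity give
\begin{equation}\label{eq-second}
\|d_Ab\|_2^2\le2\|d_A^+b\|_2^2+C\|F_A\|_2\|b\|_4^2 .
\end{equation}

\begin{lemma}\label{lem-weak}
\begin{enumerate}
\item If $A_n\in\ma$ converge weakly in $L^4$ to $A$ and $\|F^+_{A_n}\|_2$ is bounded, then $A\in\ma$ and $F_{A_n}^+\rightharpoonup F_A^+$ in $L^2$.
\item A critical point of $\YM_g$ in $\ma$ is carried by a $W^{1,4}$ bundle isomorphism to a smooth Yang--Mills connection on $P$.
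\end{enumerate}
\end{lemma}
\begin{proof}
1. Write locally $A_n=d\phi_n+b_n'$, with $\phi_n$ bounded in $W^{1,4}$ and $b_n'$ bounded in $W^{1,2}$. Rellich's theorem and the identity $d\phi_n^i\wedge d\phi_n^j=d(\phi_n^i\,d\phi_n^j)$ show that $A_n\wedge A_n\to A\wedge A$ as distributions.

2. By Uhlenbeck's theorem \cite{Uh}, a smooth connection with small energy on a ball has a Coulomb gauge in which its $W^{1,2}$-norm is at most $C\|F\|_2$. Apply this to mollifications of $A$ on a small ball. The gauge transformations are bounded in $W^{1,4}$, so in the limit $A$ has such a gauge too. A weak Yang--Mills connection is smooth in this gauge; see \cite{Uh,Se}. The transition maps between smooth representatives are smooth. We obtain a smooth connection on a bundle with $c_2=1$, by \eqref{eq-CW}, and this bundle is isomorphic to $P$.
\end{proof}

\subsection{The bubbles}
Given $p\in\R^4$, put $r=|x-p|$ and $\sigma_k=r^{-2}\iota_{x-p}\eta_k$. Then
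\begin{equation}\label{eq-sigma}
d\sigma_k=2\sigma_i\wedge\sigma_j,\qquad(r^{-1}dr\wedge\sigma_k)^+=(\sigma_i\wedge\sigma_j)^+=\frac{\eta_k}{2r^2}.
\end{equation}
Consequently $d^+(r^{-2}\sigma_k)=0$ away from $p$, and a connection $A=f(r)\sum\sigma_ke_k$ has
\begin{equation}\label{eq-radial}
F_A^+=\frac{rf'+2f-2f^2}{2r^2}\sum\eta_ke_k .
\end{equation}
For $y=(p,\lambda)$ with $\lambda>0$, the standard instanton in its singular gauge is
\[I_y=\frac{\lambda^2}{\lambda^2+r^2}\sum\sigma_ke_k,\qquad|F_{I_y}|=\frac{C\lambda^2}{(\lambda^2+r^2)^2}.\]
It extends to a smooth instanton of charge one on $S^4$. By Atiyah, Hitchin and Singer \cite{AHS}, its deformation complex has $H^0=H^2=0$, and $H^1$ is spanned by the classes of $\iota_VF_{I_y}$ with $V=\lambda v+s(x-p)$, $v\in\R^4$, $s\in\R$.

Suppose that $g$ is Euclidean on an oriented coordinate ball $B(0,3\rho)\subset X$, and let $|p|<\rho/2$. Fix a cut-off function $\chi(r)$ equal to $1$ for $r\le\rho$ and to $0$ for $r\ge2\rho$. The connection
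\[A_y=\chi(r)I_y\]
on the trivial bundle over $X\setminus\{p\}$ extends smoothly to a bundle with $c_2=1$. We regard $y\mapsto A_y$ as a smooth family of connections on $P$. Components of forms always refer to the above trivialization over $X\setminus\{p\}$.

Let $\mt_y$ be the linear span of the derivatives $\partial_yA_y$ and the forms $d_{A_y}\phi$ with $\phi\in W^{1,4}$. Lifting translations horizontally shows that $\iota_vF_{A_y}\in\mt_y$. Also $\lambda\partial_\lambda A_y=-\chi\,\iota_{x-p}F_{I_y}$ in our trivialization. Hence, for $V$ as above,
\begin{equation}\label{eq-kV}
k_V:=\lambda\,\iota_vF_{A_y}+s\chi\,\iota_{x-p}F_{I_y}\in\mt_y,\qquad k_V=\iota_VF_{I_y}\ \text{ for }r\le\rho .
\end{equation}

\subsection{The background metrics}
\begin{dfn}
A pair $(g,\Omega)$ of a smooth metric and a complex $2$-form is \emph{admissible} if $\re\Omega$ and $\im\Omega$ form a basis of $\mh_g$. It is \emph{standard at $q$} if, in some oriented coordinates centered at $q$, the metric is Euclidean and $\Omega=z\,\Theta$.
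\end{dfn}

Let $(g,\Omega)$ be admissible, with $g$ Euclidean on $B(0,3\rho)$, and suppose that $\Omega(p)=0$. Put
\[\bar a^k=\chi r^{-2}\sigma_k,\qquad\xi^k=\tfrac12\chi'r^{-3}\eta_k .\]
Then $\xi^k$ is smooth, and $d^+\bar a^k=\xi^k$ away from $p$. The components $\Omega^k$ are harmonic in the ball, so the mean value property gives $\int\Omega\wedge\xi^k=-2\pi^2\Omega^k(p)=0$. Thus $\xi^k\perp\mh_g$, and there are smooth real $1$-forms $b^k$ with
\begin{equation}\label{eq-b}
d^+b^k=-\xi^k .
\end{equation}
The form $a^k=\bar a^k+b^k$ satisfies $d^+a^k=0$ away from $p$, and $a^k-r^{-2}\sigma_k$ is smooth near $p$. As $b_1(X)=0$, these properties determine $a^k$ up to a smooth exact form. We define $\Psi=\Psi(g,\Omega,p)=\sum\Psi^k\eta_k\in\C\otimes\Lambda^+$ by
\begin{equation}\label{eq-Psi}
\pi^2\Psi^k=\lim_{\delta\to0}\int_{X\setminus B(p,\delta)}\Omega\wedge a^i\wedge a^j .
\end{equation}

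\begin{lemma}\label{lem-Psi}
The limit exists and does not depend on the choices made. For any $L^4$ solutions of \eqref{eq-b},
\begin{equation}\label{eq-Psi2}
\pi^2\Psi^k=\int_X\Omega\wedge\left(\bar a^i\wedge b^j+b^i\wedge\bar a^j+b^i\wedge b^j\right).
\end{equation}
Moreover, $\Psi$ is continuous in $(g,\Omega,p)$ for the $C^\infty$ topology, as long as $g$ stays Euclidean on the fixed ball and $\Omega(p)=0$.
\end{lemma}
\begin{proof}
By \eqref{eq-sigma}, $\Omega\wedge\bar a^i\wedge\bar a^j=\chi^2r^{-6}\Omega^kdx$, which has mean zero on every sphere around $p$. This proves \eqref{eq-Psi2} for smooth $b^k$.

Any other $L^4$ solution has the form $b^k+d\phi^k$ with $\phi^k\in W^{1,4}$. The form $\Omega\wedge a^k$ is closed away from $p$, because $\Omega$ is self-dual and $da^k$ is anti-self-dual. It is $O(r^{-2})$, so it lies in $L^{4/3}$ and is weakly closed on $X$. Hence $\int\Omega\wedge a^k\wedge d\phi=0$ for all $\phi\in W^{1,4}$. Also $\int\Omega\wedge d\phi^i\wedge d\phi^j=0$. So the integral in \eqref{eq-Psi2} is unchanged. Continuity follows from \eqref{eq-Psi2} and elliptic estimates for the coclosed solution of \eqref{eq-b}.
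\end{proof}

For small $\mu\ge0$ we set
\[\Theta_\mu=\Theta-\tfrac{i\mu}2\overline\Theta,\qquad\Pi_\mu=\C\eta_1+\C\Theta_\mu .\]
Then $\C\otimes\Lambda^+=\Pi_\mu\oplus\C\overline{\Theta_\mu}$. The next two propositions are proved in Appendix \ref{sec-app}.

\begin{prop}\label{prop-start}
There is an admissible pair $(g,\Omega)$, standard at a point $q$, with $\Psi(g,\Omega,q)\notin\Pi_0$.
\end{prop}

\begin{prop}\label{prop-pert}
Let $(g,\Omega)$ be admissible and standard at a point, and let $U$ be a neighborhood of that point. There are $\rho>0$ and admissible pairs $(g_{\mu,\tau},\Omega_{\mu,\tau})$, defined for small $\mu>0$ and for $\tau\in\C$ small depending on $\mu$, with the following properties.
\begin{enumerate}
\item They coincide with $(g,\Omega)$ outside $U$.
\item On $B(0,3\rho)$, the metric $g_{\mu,\tau}$ is Euclidean and $\Omega_{\mu,\tau}=\mu\bar w\,\eta_1+z\,\Theta_\mu+\tau\,\overline{\Theta_\mu}$.
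\item In $C^\infty$, we have $(g_{\mu,\tau},\Omega_{\mu,\tau})\to(g_{\mu,0},\Omega_{\mu,0})$ as $\tau\to0$, and $(g_{\mu,0},\Omega_{\mu,0})\to(g,\Omega)$ as $\mu\to0$.
\end{enumerate}
\end{prop}

\section{Reduction process}\label{sec-red}
In this section and the next we assume the following.
\begin{itemize}
\item[(H)] The admissible pairs $(g_\ep,\Omega_\ep)$ converge in $C^\infty$ to an admissible pair $(g_*,\Omega_*)$ as $\ep\to0$. On $B(0,3\rho)$ all the metrics are Euclidean and $\Omega_\ep(x)=Tx+\ep^2c$, where $T:\R^4\to\C\otimes\Lambda^+$ is a fixed real linear map and $c$ is a fixed vector.
\end{itemize}
Norms and self-dual parts refer to $g_\ep$, and $\ep$ is small. The parameters $y=(p,\lambda)$ range over
\[K=\{|p|\le\ep,\ \ep/2\le\lambda\le2\ep\}\quad\text{or}\quad K^*=\{|p|\le2\ep,\ \ep/4\le\lambda\le4\ep\}.\]
Constants and terms $o(1)$ are uniform in $y\in K^*$. By \eqref{eq-radial},
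\begin{equation}\label{eq-err}
|A_y|\le\frac{C\ep^2}{r(\ep^2+r^2)},\qquad F_{A_y}^+=\lambda^2\sum\xi^ke_k+O(\ep^4)\ \text{ uniformly on }X .
\end{equation}
In particular $\|A_y\|_{L^4(r\ge\ep^{3/4})}=o(1)$.

\subsection{Linear theory}
We use logarithmic cut-off functions as in \cite[Section 7.2]{DK}. If $0<\beta_1<\beta_2<1$, a radial function can pass between the values $0$ and $1$ on $\ep^{\beta_2}\le r\le\ep^{\beta_1}$ with differential of size $o(1)$ in $L^4$.

\begin{lemma}\label{lem-R}
There is a linear map sending each self-dual $\xi\in L^2$ with values in $\operatorname{ad}P$ to a pair $b\in L^4$, $\omega\in\mh_{g_\ep}\otimes\su$ such that
\[d_{A_y}^+b+\omega=\xi,\qquad\|b\|_4+\|\omega\|_2\le C\|\xi\|_2 .\]
\end{lemma}
\begin{proof}
Write $\xi=\xi_1+\xi_2$, where $\xi_1$ is the restriction of $\xi$ to $r<\ep^{1/2}$. Since $H^2=0$ for $I_y$, we can solve $d_{I_y}^+b_1=\xi_1$ on $S^4$. On $X$ we can solve $d^+b_2+\omega=\xi_2$. By conformal invariance and the embedding $W^{1,2}\subset L^4$,
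\[\|b_1\|_4+\|b_2\|_4+\|\omega\|_2\le C\|\xi\|_2 .\]
Take logarithmic cut-offs $\zeta_1$, equal to $1$ for $r\le\ep^{1/2}$ and to $0$ for $r\ge\ep^{1/4}$, and $\zeta_2$, equal to $1$ for $r\ge\ep^{1/2}$ and to $0$ for $r\le\ep^{3/4}$. For $b=\zeta_1b_1+\zeta_2b_2$ we find
\[d_{A_y}^+b+\omega-\xi=(1-\zeta_2)\omega+\left(d\zeta_1\wedge b_1+d\zeta_2\wedge b_2+\zeta_2[A_y\wedge b_2]\right)^+ .\]
The right side has $L^2$-norm $o(1)\|\xi\|_2$, and a Neumann series removes it.
\end{proof}

\begin{lemma}\label{lem-K}
If $b\in L^4$ and $d_{A_y}^+b\in L^2$, then
\[\inf_{k\in\mt_y}\|b-k\|_4\le C\|d_{A_y}^+b\|_2+o(1)\|b\|_4 .\]
\end{lemma}
\begin{proof}
Let $N$ denote any quantity bounded by an expression of the form on the right side. With $\zeta=\zeta_1$ as above,
\[\|d_{I_y}^+(\zeta b)\|_2+\|d^+((1-\zeta)b)\|_2\le N .\]
We approximate the two pieces separately.

\medskip\noindent\textsc{Step 1 (The inner piece).} Use the round metric on $S^4$ obtained by stereographic projection from $(x-p)/\lambda$. Hodge theory for $I_y$ gives
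\[\zeta b=d_{I_y}\phi+\iota_VF_{I_y}+b',\qquad\|b'\|_4\le N,\qquad|v|+|s|+\|\phi\|_{W^{1,4}(S^4)}\le C\|b\|_4 .\]
On $r\ge\rho/2$ both $\iota_VF_{I_y}$ and $k_V$ have $L^4$-norm at most $C\ep^2\|b\|_4$.

Let $D=\{\rho/2<r<\rho\}$. The round volume form on $D$ is comparable to $\ep^4dx$, so $\|\phi\|_{L^4(D,dx)}\le C\ep^{-1}\|b\|_4$. On $D$ we also have $\zeta b=0$ and $|I_y|\le C\ep^2$. Hence $\|d\phi\|_{L^4(D)}\le N$. By the Poincar\'e inequality, the mean $\phi_D$ of $\phi$ over $D$ satisfies
\[\|\phi-\phi_D\|_{L^4(D)}\le N,\qquad|\phi_D|\le C\ep^{-1}\|b\|_4 .\]
Interpolate across $D$, with a fixed cut-off, between $\phi$ on $r\le\rho/2$ and the constant $\phi_D$ on the rest of $X$. The resulting section $\tilde\phi$ satisfies $\|d_{A_y}\tilde\phi\|_{L^4(r\ge\rho/2)}\le N$. By \eqref{eq-kV}, we get $\|\zeta b-d_{A_y}\tilde\phi-k_V\|_4\le N$.

\medskip\noindent\textsc{Step 2 (The outer piece).} Since $b_1(X)=0$,
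\[(1-\zeta)b=d\phi+b',\qquad\|b'\|_4\le N,\qquad\|d\phi\|_4\le C\|b\|_4 .\]
Put $r_0=\ep^{1/2}$, and normalize $\phi$ to have mean zero on $B(p,r_0)$. On this ball $d\phi=-b'$, so $\|\phi\|_{L^4(B(p,r_0))}\le r_0N$. The embedding $W^{1,4}\subset L^{16}$ shows that the mean of $\phi$ over $X$ is at most $Cr_0^{-1/4}\|b\|_4$. Hence $\|\phi\|_4\le C\ep^{-1/8}\|b\|_4$.

Multiply $\phi$ by a cut-off equal to $0$ for $r\le r_0/2$ and to $1$ for $r\ge r_0$, and call the result $\tilde\phi$. Then $\|d\tilde\phi-d\phi\|_4\le N$. As $|A_y|\le C\ep^{1/2}$ on the support of $\tilde\phi$, we also have $\|[A_y,\tilde\phi]\|_4\le C\ep^{3/8}\|b\|_4$. Thus $\|(1-\zeta)b-d_{A_y}\tilde\phi\|_4\le N$.
\end{proof}

\subsection{Solvability of the nonlinear problem}
\begin{prop}\label{prop-exist}
For every $y\in K^*$ there is $A=A_y+b\in\ma$ with $\|b\|_4\le C\ep^2$ and $F_A^+\in\mh_{g_\ep}\otimes\su$.
\end{prop}
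\begin{proof}
Let $\xi\mapsto(b_\xi,\omega_\xi)$ be the map of Lemma \ref{lem-R}. By \eqref{eq-err}, the map $\xi\mapsto-F_{A_y}^+-(b_\xi\wedge b_\xi)^+$ is a contraction of a ball of radius $C\ep^2$ in $L^2$. At its fixed point, $F^+_{A_y+b_\xi}=-\omega_\xi$.
\end{proof}

\subsection{A priori estimate}
We shall minimize the energy over the set
\[\mU_\ep=\{A_y+b\in\ma:\ y\in K,\ \|b\|_4\le\ep\}.\]

\begin{prop}\label{prop-apriori}
If $A\in\mU_\ep$ and $\|F_A^+\|_2\le\ep^2$, then $A$ is gauge equivalent to $A_y+b$ with $y\in K^*$ and
\[\|b\|_4+\|F_{A_y+b}-F_{A_y}\|_2\le C\ep^2 .\]
\end{prop}
\begin{proof}
Minimize $\|u^*A-A_y\|_4$ over $y\in K^*$ and gauge transformations $u\in W^{1,4}$. Along a minimizing sequence, $u$ is bounded in $W^{1,4}$. So a subsequence converges weakly and almost everywhere, and the minimum is attained. Put $b=u^*A-A_y$. Then $\|b\|_4\le\ep$.

We claim that $y$ lies in the interior of $K^*$. By the definition of $\mU_\ep$, there is $y'\in K$ with $\|u^*A_{y'}-A_y\|_4\le2\ep$. Suppose that $y\in\partial K^*$ along a sequence $\ep\to0$, and dilate by $1/\ep$. In their regular gauges, $A_y$ and $A_{y'}$ subconverge smoothly on compact sets to instantons with different parameters. The maps $u$ subconverge weakly in $W^{1,4}_{\rm loc}$ to a gauge equivalence between them. This is impossible, because $|F|$ determines the center and the scale.

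We may therefore vary both $y$ and the gauge of $A_y$, and obtain $\int|b|^2\langle b,k\rangle=0$ for all $k\in\mt_y$. Hence
\[\|b\|_4^4=\int|b|^2\langle b,b-k\rangle\le\|b\|_4^3\,\|b-k\|_4 .\]
On the other hand, $d_{A_y}^+b=F_{u^*A}^+-F_{A_y}^+-(b\wedge b)^+$. Lemma \ref{lem-K} now yields
\[\|b\|_4\le C\ep^2+C\|b\|_4^2+o(1)\|b\|_4 ,\]
so $\|b\|_4\le C\ep^2$. The curvature estimate follows from \eqref{eq-second}.
\end{proof}

\section{Energy expansion}\label{sec-exp}
For $A=A_y+b\in\ma$, define $\mo(A)=\sum\mo^k\eta_k\in\C\otimes\Lambda^+$ by
\[\mo^k=-\frac1{2\pi^2}\int_X\Omega_\ep\wedge F_A^k .\]
This vector records the projection of $F_A^+$ to $\mh_{g_\ep}\otimes\su$. So there is $C_0>0$, depending only on $(g_*,\Omega_*)$, such that
\begin{equation}\label{eq-C0}
|\mo(A)|\le C_0\|F_A^+\|_2,\qquad\text{and}\qquad\|F_A^+\|_2\le C_0|\mo(A)|\ \text{ if }F_A^+\in\mh_{g_\ep}\otimes\su .
\end{equation}
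Write $\Psi=\Psi(g_*,\Omega_*,0)$, and introduce the polynomial map
\begin{equation}\label{eq-Phi}
\Phi(p,\lambda)=\lambda^2\left(Tp+\ep^2c+\lambda^2\Psi\right).
\end{equation}

\begin{prop}\label{prop-exp}
Let $A=A_y+b\in\ma$ with $y\in K^*$ and $\|b\|_4\le C\ep^2$. Then $\mo(A)=O(\ep^3)$. If also $\|F_A^+\|_2=O(\ep^3)$, then
\[\mo(A)=\Phi(y)+o(\ep^4).\]
\end{prop}
\begin{proof}
\textsc{Step 1 (An exact identity).} The components $A^k$ belong to $L^s$ for all $s<4$, so the formula $F_A^k=dA^k-2A^i\wedge A^j$ holds weakly across $p$. Since $\Omega_\ep$ is closed,
\[\pi^2\mo^k=\int_X\Omega_\ep\wedge A^i\wedge A^j .\]
By \eqref{eq-sigma} and the mean value property,
\[\int_X\Omega_\ep\wedge A_y^i\wedge A_y^j=2\pi^2\Omega_\ep^k(p)\int_0^\infty\frac{\chi^2\lambda^4r\,dr}{(\lambda^2+r^2)^2}=\pi^2\lambda^2\Omega^k_\ep(p)+O(\ep^5),\]
where we used $|\Omega_\ep(p)|\le C\ep$. Put $\bar a_\ep=\lambda^{-2}A_y$ and $b_\ep=\lambda^{-2}b$. Then
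\begin{equation}\label{eq-O}
\mo^k=\lambda^2\Omega_\ep^k(p)+\frac{\lambda^4}{\pi^2}\int_X\Omega_\ep\wedge\left(\bar a_\ep^i\wedge b_\ep^j+b_\ep^i\wedge\bar a_\ep^j+b_\ep^i\wedge b_\ep^j\right)+O(\ep^5).
\end{equation}
Near $p$ we have $|\Omega_\ep|\le C(\ep+r)$, so $|\Omega_\ep||\bar a_\ep|\le Cr^{-2}$ by \eqref{eq-err}. It follows that $\Omega_\ep\wedge\bar a_\ep^k\to\Omega_*\wedge\bar a^k$ in $L^{4/3}$, where $\bar a^k$ is centered at $0$. As $b_\ep$ is bounded in $L^4$, the integral in \eqref{eq-O} is bounded. This proves the first assertion.

\medskip\noindent\textsc{Step 2 (The limit of the integral).} Assume that $\|F_A^+\|_2=O(\ep^3)$. It suffices to consider a sequence $\ep\to0$ along which $b_\ep\rightharpoonup b_*$ in $L^4$. We have
\[d^+b_\ep=\lambda^{-2}F_A^+-\lambda^{-2}F_{A_y}^+-[A_y\wedge b_\ep]^+-\lambda^2(b_\ep\wedge b_\ep)^+ .\]
Since $\|A_y\|_{12/5}\to0$, the right side converges in $L^{3/2}$ to $-\sum\xi^ke_k$. So $b_*$ solves \eqref{eq-b} for $g_*$.

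Decompose $b_\ep=d\phi_\ep+b_\ep'$ with $b_\ep'$ coclosed. Then $d\phi_\ep$ is bounded in $L^4$, while $b_\ep'$ is bounded in $W^{1,3/2}$ and hence precompact in $L^2$. Because $\int\Omega_\ep\wedge d\phi_\ep^i\wedge d\phi_\ep^j=0$, we obtain
\[\int_X\Omega_\ep\wedge b_\ep^i\wedge b_\ep^j\to\int_X\Omega_*\wedge b_*^i\wedge b_*^j .\]
The other two terms converge by Step 1. By Lemma \ref{lem-Psi}, the integral in \eqref{eq-O} tends to $\pi^2\Psi^k$.
\end{proof}

\section{Search for a local minimizer and conclusion of the proof of Theorem \ref{thm-main}}\label{sec-conc}
\subsection{A local minimizer which is not an instanton}
\begin{prop}\label{prop-min}
Let $(g_*,\Omega_*)$ and $T$ be as in \textup{(H)}. Assume that $T$ is injective, that its image $\Pi$ is a complex subspace, and that $\Psi\notin\Pi$. There is $\vartheta>0$, depending only on $(g_*,\Omega_*)$, with the following property.

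Suppose that \textup{(H)} holds with $c+(1+i\vartheta)\Psi\in\Pi$, and that $\ep$ is small. Then every smooth metric $g$ with $|g-g_\ep|_{g_\ep}\le\ep^5$ has a smooth Yang--Mills connection $A$ on $P$ which is an $L^4$-local minimizer of $\YM_g$ and satisfies
\[C^{-1}\ep^8\le\YM_g(A)-8\pi^2\le C\ep^8 .\]
Moreover, $\big\||F_A|-|F_{A_y}|\big\|_2\le C\ep^2$ for some $y\in K$.
\end{prop}
\begin{proof}
Let $\delta=\operatorname{dist}(\Psi,\Pi)>0$, and fix $\vartheta>0$ with $96\,C_0^2|\Psi|\vartheta\le\delta$. Write $c=-(1+i\vartheta)\Psi+Tv$. Then
\[\Phi(p,\lambda)=\lambda^2\left[T(p+\ep^2v)+\big(\lambda^2-(1+i\vartheta)\ep^2\big)\Psi\right].\]
Since $\Pi$ is a complex subspace,
\begin{equation}\label{eq-lower}
|\Phi(p,\lambda)|\ge\frac{\delta\ep^2}{16}\,\big|\lambda^2-(1+i\vartheta)\ep^2\big|\ge\frac{\delta\vartheta\ep^4}{16}\qquad\text{on }K^* .
\end{equation}

\noindent\textsc{Step 1 (Upper bound).} Apply Proposition \ref{prop-exist} at $y=(-\ep^2v,\ep)\in K$, where $|\Phi|=\vartheta|\Psi|\ep^4$. By \eqref{eq-C0} and the first part of Proposition \ref{prop-exp}, the resulting connection has $\|F^+\|_2=O(\ep^3)$. The second part then gives
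\[\|F^+\|_2\le C_0\vartheta|\Psi|\ep^4+o(\ep^4).\]
This connection belongs to $\mU_\ep$.

\medskip\noindent\textsc{Step 2 (Minimization).} The set $\mU_\ep$ is bounded in $L^4$. By Lemma \ref{lem-weak} and the compactness of $K$, the functional $\YM_g$ attains its minimum on $\mU_\ep$ at some $A$.

For connections of bounded energy, the $L^2$-norms of the self-dual curvatures with respect to $g$ and $g_\ep$ differ by $O(\ep^5)$. By Step 1 and \eqref{eq-CW}, we get for the metric $g_\ep$
\[\|F_A^+\|_2\le2C_0\vartheta|\Psi|\ep^4 .\]

\noindent\textsc{Step 3 (The minimizer is an interior point).} By Proposition \ref{prop-apriori}, after a gauge transformation $A=A_y+b$ with $y\in K^*$ and $\|b\|_4\le C\ep^2$. Proposition \ref{prop-exp} and \eqref{eq-C0} give
\begin{equation}\label{eq-two}
|\Phi(y)|\le C_0\|F_A^+\|_2+o(\ep^4)\le3C_0^2\vartheta|\Psi|\ep^4 .
\end{equation}
By \eqref{eq-lower} and the choice of $\vartheta$, we have $|\lambda^2-\ep^2|\le\ep^2/2$. Then \eqref{eq-two} and the injectivity of $T$ give $|p|\le C\ep^2$. So $y\in K$, and $\|b\|_4<\ep$.

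Thus every connection in $\ma$ which is $L^4$-close to $A_y+b$ belongs to $\mU_\ep$. Hence $A_y+b$ is a local minimizer of $\YM_g$ in $\ma$. By Lemma \ref{lem-weak} it is equivalent to a smooth Yang--Mills connection, which is again a local minimizer.

Finally, \eqref{eq-lower} and the first inequality in \eqref{eq-two} give $\|F_A^+\|_2\ge C^{-1}\ep^4$. This bound and the bound in Step 2 remain valid for $g$, with other constants. The energy estimate follows from \eqref{eq-CW}, and the last assertion from Proposition \ref{prop-apriori}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm-main}}
Let $(g^0,\Omega^0)$ and $q$ be given by Proposition \ref{prop-start}. All $C^m$-norms below refer to $g^0$. We construct admissible pairs $(g^m,\Omega^m)$, standard at $q$ in the same coordinates, with $\Psi(g^m,\Omega^m,q)\notin\Pi_0$.

Suppose that $(g^{m-1},\Omega^{m-1})$ has been constructed. By Lemma \ref{lem-Psi}, there is a point $p_m\ne q$ on $\{z=0\}$, within distance $1/m$ of $q$, at which $\Psi\notin\Pi_0$. After a translation in $w$, the pair is standard at $p_m$ as well. Apply Proposition \ref{prop-pert} at $p_m$, with a neighborhood $U$ whose closure does not contain $q$.

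For small $\mu>0$, Lemma \ref{lem-Psi} shows that
\[\Psi:=\Psi(g_{\mu,0},\Omega_{\mu,0},p_m)\notin\Pi_\mu .\]
The map $T(z,w)=\mu\bar w\,\eta_1+z\Theta_\mu$ is injective, with image $\Pi_\mu$. Let $\vartheta$ be given by Proposition \ref{prop-min}, and define $\tau_0\in\C$ by
\[\tau_0\overline{\Theta_\mu}+(1+i\vartheta)\Psi\in\Pi_\mu .\]
The family $(g_{\mu,\ep^2\tau_0},\Omega_{\mu,\ep^2\tau_0})$ then satisfies all the assumptions of Proposition \ref{prop-min}.

Let $(g^m,\Omega^m)$ be the member of this family with $\ep=\ep_m$. We choose first $\mu$ and then $\ep_m$ so small that the following hold.
\begin{itemize}
\item $\Psi(g^m,\Omega^m,q)\notin\Pi_0$. This is possible by Lemma \ref{lem-Psi}.
\item $\|g^m-g^{m-1}\|_{C^m}\le2^{-m-2}\min\{1,\ep_1^5,\dots,\ep_{m-1}^5\}$.
\item Proposition \ref{prop-min} applies, and the connections it produces have energy in $(8\pi^2,8\pi^2+1/m)$, of which at most $1/m$ lies outside the ball of radius $1/m$ around $p_m$.
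\end{itemize}
The metrics $g^m$ converge in $C^\infty$ to a metric $g$, and $|g-g^m|_{g^m}\le\ep_m^5$ for every $m\ge1$. Applying Proposition \ref{prop-min} to this one metric $g$, for each $m$, gives the connections $A_m$. Since $p_m\to q$, they have all the stated properties. \qed

\appendix
\section{Construction of the background metrics}\label{sec-app}
We use a standard fact \cite[Section 1.1]{DK}. A rank three subbundle of $\Lambda^2$ on which the wedge product is positive definite is the bundle $\Lambda^+$ of a unique conformal structure. Together with a volume form it determines a metric, which depends smoothly on these data. Changing the metric in order to make a given closed form self-dual is a familiar device; see for instance \cite{ADK}.

When we perturb an admissible pair, we keep the volume form and change $\Omega$ by an exact form. Since $b^+(X)=2$, the new pair is admissible as soon as the new form is self-dual.

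\subsection{Proof of Proposition \ref{prop-start}}
\noindent\textsc{Step 1 (A standard pair).} Take any metric on $Y$ and a basis $\omega_1,\omega_2$ of its closed self-dual forms. They are linearly independent at some point. Otherwise $\omega_2=f\omega_1$ on a ball where $\omega_1\neq0$. Then $df\wedge\omega_1=0$, so $f$ is constant, and this contradicts unique continuation.

After a change of basis, we may choose oriented coordinates, orthonormal at this point, in which $\Omega=\omega_1+i\omega_2$ equals $\Theta$ at the origin. Write $\Omega-\Theta=d\beta$ with $|\beta|=O(|x|^2)$. Replace $\Omega$ by $\Omega-d(\zeta\beta)$, where $\zeta$ is a cut-off at a small scale $\delta$. The new form equals $\Theta$ near $0$, and is uniformly close to $\Theta$ on the support of $\zeta$.

Its real and imaginary parts, together with a form interpolating between $\eta_1$ and a third self-dual form of the old metric, span a positive subbundle. This subbundle is Euclidean near $0$ and unchanged off the support of $\zeta$. So we may assume that the metric is Euclidean and $\Omega=\Theta$ near $0$.

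Now blow up the origin of $\C^2$. The resulting manifold is $X$. In the chart $(z,w)\mapsto(z,zw)$, the form $\Theta$ pulls back to $z\,dz\wedge dw$. Near the exceptional curve choose a Hermitian metric which is Euclidean in this chart near the point $q=(0,0)$, and which joins the old metric. Forms of type $(2,0)$ are self-dual for every Hermitian metric. We obtain an admissible pair $(g,\Omega)$, standard at $q$.

\medskip\noindent\textsc{Step 2 (The first variation of $\Psi$).} Put $a=a^1$ and $\alpha=a^2+ia^3$. The condition $\Psi\notin\Pi_0$ means that $\Psi^2+i\Psi^3\ne0$. By \eqref{eq-Psi}, $\pi^2(\Psi^2+i\Psi^3)=iJ$, where
\[J=\lim_{\delta\to0}\int_{X\setminus B(q,\delta)}\Omega\wedge a\wedge\alpha .\]
It suffices to find a perturbation, supported away from $q$, along which $J$ has nonzero derivative.

Near $q$, the forms $a$ and $\alpha$ differ by smooth forms from
\[a_0=\tfrac i2(\partial-\bar\partial)r^{-2},\qquad\alpha_0=r^{-4}(z\,dw-w\,dz).\]
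There we have $\Omega\wedge\alpha_0=0$ and $\Omega\wedge a_0=d(-\tfrac i2r^{-2}\Omega)$. Hence $\Omega\wedge\alpha$ and $\Omega\wedge a+d(\tfrac i2\chi r^{-2}\Omega)$ are smooth closed $3$-forms on $X$. They are exact, since $b_3(X)=0$. By Hodge theory, an exact $3$-form is the differential of a self-dual form. So there are self-dual forms $\theta_a,\theta_\alpha$ with
\[d\theta_a=\Omega\wedge a,\qquad d\theta_\alpha=\Omega\wedge\alpha,\]
such that $\theta_\alpha$ and $\theta_a+\tfrac i2\chi r^{-2}\Omega$ are smooth. In the part $O=\{z\ne0\}$ of the chart, write
\[\theta_a=u_a\Omega+v_a\overline\Omega+\ell_a\eta_1,\qquad\theta_\alpha=u_\alpha\Omega+v_\alpha\overline\Omega+\ell_\alpha\eta_1 .\]

Let $\beta$ be a complex $1$-form with compact support in $O$. Put $\Omega_t=\Omega+t\,d\beta$. Define $g_t$ by letting $\re\Omega_t$, $\im\Omega_t$ and $\eta_1$ span $\Lambda^+$ over $O$. For small real $t$ this pair is admissible and standard at $q$. By elliptic estimates, the corresponding forms $a_t,\alpha_t$ can be chosen so that $a_t-a$ and $\alpha_t-\alpha$ are smooth and $O(t)$ in $C^1$. Integrating by parts,
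\[J_t-J=t\int d\beta\wedge a\wedge\alpha+\int d(a_t-a)\wedge\theta_\alpha-\int d(\alpha_t-\alpha)\wedge\theta_a+O(t^2).\]
The form $\theta_\alpha+t(u_\alpha d\beta+v_\alpha d\bar\beta)$ is $g_t$-self-dual, so its wedge product with $da_t$ vanishes. Also $da\wedge\theta_\alpha=0$. Therefore
\[d(a_t-a)\wedge\theta_\alpha=-t\,da_t\wedge(u_\alpha d\beta+v_\alpha d\bar\beta),\]
and the last integral is treated in the same way. We conclude that
\[\frac{dJ_t}{dt}\Big|_{t=0}=\int d\beta\wedge\Xi+\int d\bar\beta\wedge(v_a\,d\alpha-v_\alpha\,da),\qquad\Xi:=a\wedge\alpha-u_\alpha\,da+u_a\,d\alpha .\]

Suppose that this vanishes for every $\beta$. Replacing $\beta$ by $i\beta$ separates the two integrals, so $d\Xi=0$ in $O$.

Near $q$, the functions $u_\alpha$ and $u_a+\frac i2r^{-2}$ are smooth functions divided by $z$. In the cone $|z|>|w|$ it follows that $d\Xi=d\Xi_0+O(r^{-6})$, where
\[\Xi_0=a_0\wedge\alpha_0-\tfrac i2r^{-2}d\alpha_0=i\,\partial r^{-2}\wedge\alpha_0-d\big(\tfrac i2r^{-2}\alpha_0\big)=-ir^{-6}\Theta-d\big(\tfrac i2r^{-2}\alpha_0\big).\]
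Thus $|d\Xi_0|$ is a positive multiple of $r^{-7}$, which contradicts $d\Xi=0$. Hence $J_t\neq0$ for some $\beta$ and some small $t$. \qed

\subsection{Proof of Proposition \ref{prop-pert}}
Choose $R>0$ so that the polydisc $\{|z|,|w|\le6R\}$ lies in $U$ and in the standard chart. We take $3\rho=R/2$.

\medskip\noindent\textsc{Step 1 (The linear term).} Let $\zeta_0$ be a cut-off function on $\C$, equal to $1$ on the disc of radius $4R$ and supported in the disc of radius $5R$. Put $\phi(w)=\frac i2|w|^2\zeta_0(w)$ and $\phi_w=\partial\phi/\partial w$. We have
\[d(\phi\,d\bar w+z\phi_w\,d\bar z)=-2i\phi_w\,\eta_1+z\,d\phi_w\wedge d\bar z .\]
Since $d\zeta_0(z)$ vanishes near $z=0$, it follows that
\[\Omega_{\mu,0}:=\Omega+\mu\,d\big[\zeta_0(z)(\phi\,d\bar w+z\phi_w\,d\bar z)\big]=-2i\mu\,\zeta_0(z)\phi_w\,\eta_1+z\,\widetilde\Theta,\]
where $\widetilde\Theta=\Theta+O(\mu)$ is smooth and equals $\Theta$ near the boundary of the polydisc.

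Define $g_{\mu,0}$ by letting $\eta_1$, $\re\widetilde\Theta$ and $\im\widetilde\Theta$ span $\Lambda^+$. Then $\Omega_{\mu,0}$ is self-dual. On $\{|z|,|w|\le4R\}$ we have $\widetilde\Theta=\Theta_\mu$. There $g_{\mu,0}$ is Euclidean and $\Omega_{\mu,0}=\mu\bar w\,\eta_1+z\Theta_\mu$.

\medskip\noindent\textsc{Step 2 (The constant term: the form).} Now fix $\mu$. The symbol $O(\tau)$ refers to every $C^m$-norm, with constants depending on $\mu$.

Let $\zeta(z)$ equal $1$ for $|z|\le R$ and $0$ for $|z|\ge2R$. Let $\psi(w)$ equal $1$ for $|w|\le2R$ and $0$ for $|w|\ge3R$. Choose a $1$-form $\beta$ with $d\beta=\overline{\Theta_\mu}$, and put
\[\widetilde\Omega=\Omega_{\mu,0}+\tau\,d(\zeta\psi\beta).\]
The difficulty is that $\re\Omega_{\mu,0}$ and $\im\Omega_{\mu,0}$ are dependent along $z=0$. We correct $\widetilde\Omega$ so that the same is true of it along a nearby surface.

For $R<|w|<4R$, set $z_\tau=z-\psi\bar\tau\bar w/w$ and $S=\{z_\tau=0\}$. At the points of $S$ with $|w|\le2R$,
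\[\widetilde\Omega=\bar w\left(\mu\eta_1+2\re\big(\bar\tau w^{-1}\Theta_\mu\big)\right),\]
which is a complex multiple of a real form. The same is true at the points of $S$ with $|w|\ge3R$.

Define $f(w)$ by requiring that $\widetilde\Omega$ pull back to $f\,dx_2\wedge dx_3$ on $S$. Then $f=\mu\bar w+O(\tau)$ does not vanish. Along $S$, the $2$-form $if\im(\widetilde\Omega/f)$ is $O(\tau)$, is supported in $2R\le|w|\le3R$, and pulls back to zero on $S$. So it equals
\[dz_\tau\wedge\gamma+d\bar z_\tau\wedge\gamma'\]
along $S$, for $1$-forms $\gamma,\gamma'=O(\tau)$ supported in $2R\le|w|\le3R$. Define
\[\Omega_{\mu,\tau}=\widetilde\Omega-d\big[\zeta\,(z_\tau\gamma+\bar z_\tau\gamma')\big].\]
Along $S$ this form equals $f\kappa$, where $\kappa=\eta_1+O(\tau)$ is real. On $\{|z|\le R,\ |w|\le2R\}$ it has the form required in the proposition.

\medskip\noindent\textsc{Step 3 (The constant term: the metric).} Outside the compact set
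\[Z=\{|z|\le2R,\ |w|\le3R\}\setminus\{|z|<R,\ |w|<2R\},\]
the form $\Omega_{\mu,\tau}$ is self-dual for $g_{\mu,0}$. We cover $Z$ by two open sets.

On $N_1=\{|z|<R,\ R<|w|<4R\}$, regard $f$ and $\kappa$ as depending only on $w$. Taylor's formula gives
\[\Omega_{\mu,\tau}=f\kappa+z_\tau\nu+\bar z_\tau\nu',\qquad\nu=\Theta_\mu+O(\tau),\quad\nu'=O(\tau).\]
We rewrite this as $\Omega_{\mu,\tau}=f\kappa'+z_\tau\Theta'$, where
\[\kappa'=\kappa+2\re(\bar z_\tau\nu'/f),\qquad\Theta'=\nu-(f/\bar f)\,\overline{\nu'} .\]
So the real and imaginary parts of $\Omega_{\mu,\tau}$ lie in the span of $\kappa'$, $\re\Theta'$ and $\im\Theta'$. This span is $O(\tau)$-close to the Euclidean $\Lambda^+$.

On $N_2=\{R/2<|z|<3R,\ |w|<4R\}$, the span of $\eta_1$, $\re\Omega_{\mu,\tau}$ and $\im\Omega_{\mu,\tau}$ has the same two properties.

Write these two subbundles as graphs of real linear maps $h:\Lambda^+\to\Lambda^-$, and take $h=0$ on $X\setminus Z$. The condition that the complexified graph contain $\Omega_{\mu,\tau}$ is $h(\Omega_{\mu,\tau}^+)=\Omega_{\mu,\tau}^-$, which is affine in $h$. A fixed partition of unity therefore gives a global solution $h=O(\tau)$ supported in $N_1\cup N_2$. Its graph defines $g_{\mu,\tau}$. Since $N_1\cup N_2$ does not meet $B(0,R/2)$, the metric stays Euclidean on this ball, and all three assertions follow. \qed

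\end{document}
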